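\documentclass[oneside,10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{externaltheorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{df}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GE}{GE}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\Ht}{Ht}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\inv}{^{-1}}

\title{Elementary generation of $\SL_2(\ZZ[t,t^{-1}])$}
\author{Claude}
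\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that $\SL_2(\ZZ[t,t\inv])$ is generated by elementary matrices, and hence by four elements. This settles a question left open by Bachmuth and Mochizuki in 1982. Elementary generation also holds with $\ZZ$ replaced by the ring of integers of any number field, once a suitable integer is inverted.
\end{abstract}
\maketitle

\section{Introduction}
The Euclidean algorithm writes every matrix of determinant one over $\ZZ$, or over a polynomial ring in one variable over a field, as a product of elementary matrices. A.~Suslin~\cite{Su77} proved that for $n\geq 3$ the equality $\SL_n(R)=\E_n(R)$ persists for all polynomial and Laurent polynomial rings $R$ over $\ZZ$ or over a field. Matrices of size two behave differently. P.~Cohn~\cite{Co66} found non-elementary matrices in $\SL_2(\ZZ[t])$ and $\SL_2(k[x,y])$, and F.~Grunewald, J.~Mennicke and L.~Vaserstein~\cite{GMV94} showed that $\SL_2(\ZZ[t])$ has free quotients of every finite rank.

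For Laurent polynomials, S.~Bachmuth and H.~Mochizuki~\cite{BM82} proved that $\SL_2\neq\E_2$ over $\ZZ[t_1^{\pm1},\ldots,t_m^{\pm 1}]$ for all $m\geq 2$. Their method does not apply to $m=1$. This remaining case is Problem~(MA1) in the list of G.~Baumslag, A.~Myasnikov and V.~Shpilrain~\cite{BMS}: is $\GL_2(\ZZ[t,t\inv])$ generated by elementary and diagonal matrices?

To our knowledge, even the finite generation of this group has remained open, and the results nearest to it are negative. S.~Krsti\'c and J.~McCool~\cite{KM97} proved that it is not finitely presented. K.-U.~Bux and K.~Wortman~\cite{BW06} gave a geometric proof of this by means of an action on a product of two trees, and K.~Knudson~\cite{Kn08} showed that the second homology of $\SL_2(\ZZ[t,t\inv])$ is not finitely generated. We refer to P.~Abramenko~\cite{Ab08} for further negative results and for a discussion of both generation problems. The positive results on $\SL_2(A[t,t\inv])$ that we know of concern rings $A$ with very few primes, such as discrete valuation rings (see~\cite{BM82,Ab08}).

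We answer both questions in the affirmative.
\begin{theorem}\label{thm:main}
One has $\SL_2(\ZZ[t,t\inv])=\E_2(\ZZ[t,t\inv])$. This group is generated by
\[\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad \begin{pmatrix}1&0\\1&1\end{pmatrix},\quad \begin{pmatrix}1&t\\0&1\end{pmatrix},\quad \begin{pmatrix}1&0\\t\inv&1\end{pmatrix}.\]
Moreover, $\SL_2(A[t,t\inv])=\E_2(A[t,t\inv])$ for every subring $A$ of $\QQ$.
\end{theorem}
It follows that the abelianization of $\SL_2(\ZZ[t,t\inv])$ is $\ZZ/12\oplus\ZZ/6$ (Corollary~\ref{cor:ab}). The method extends to all number fields.
\begin{theorem}\label{thm:nf}
Let $K$ be a number field with ring of integers $\OO$. There is an integer $N\geq 1$ such that $\SL_2(A[t,t\inv])=\E_2(A[t,t\inv])$ for every ring $A$ with $\OO[1/N]\subseteq A\subseteq K$. If such a ring $A$ is finitely generated, then so is the group $\SL_2(A[t,t\inv])$.
\end{theorem}
We do not determine for which $K\neq\QQ$ one can take $N=1$.

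Our argument has a parallel in the proof of the Horrocks theorem for Steinberg groups by A.~Lavrenov and S.~Sinchuk~\cite{LS20}, which builds on work of M.~Tulenbaev~\cite{Tu83}. Over a local ring $(A,\mathfrak m)$ they encode an element of the Steinberg group of $A[X\inv]+\mathfrak m[X]$ by a triple: a factor over $A[X]$, a factor over $A[X\inv]$, and a unit of $A$. They then follow the triple under generators of degree at most one. A generator $x_\alpha(aX\inv)$ multiplies the unit by an explicit factor $1+am$, see~\cite[\S~5.4]{LS20}.

We use similar bookkeeping over $\ZZ$, where the splitting into positive and negative powers of $t$ is available only rationally. To every $\QQ$-plane $W$ spanned by a basis of $\QQ[t,t\inv]^2$ we attach a triple $(\Lambda_+,\Lambda_-,h)$. Here $\Lambda_\pm$ are two lattices in $W$, which record the constant terms of the two factors. The scalar $h$ is no longer a unit but a positive integer, and it equals $1$ exactly when $W$ is spanned by a basis of $\ZZ[t,t\inv]^2$. A move of degree one multiplies $h$ by the determinant of a vector of $\Lambda_+$ and a vector of $\Lambda_-$ (Lemma~\ref{lem:move}). Thus $h$ can serve as the norm in a Euclidean algorithm. None of the theorems of~\cite{LS20} is needed.

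Any two planes can be joined by a chain of moves, because $\QQ[t,t\inv]$ is Euclidean. We show that the largest value of $h$ along a chain between two integral planes can be lowered until it is $1$. Minkowski's theorem on linear forms supplies enough moves that decrease $h$, except in its boundary case (Proposition~\ref{prop:Z}). In the boundary case we use moves that preserve $h$. The main point is that a suitably chosen sequence of them must stop, since otherwise certain denominators would grow without bound (Proposition~\ref{prop:flat}). The outcome is a criterion for principal ideal domains, Theorem~\ref{thm:criterion}. For Theorem~\ref{thm:nf} we verify it with Vaserstein's theorem on congruence subgroups in place of Minkowski's.

Other ingredients also have precedents. Our planes correspond to certain vertices of the product of trees used in~\cite{BW06,Kn08}. They define vector bundles on $\mathbb P^1_\ZZ$, which C.~Hanna~\cite{Ha78} studied by Euclidean descent. The number $h$ is an arithmetic form of the Toeplitz determinant, or $\tau$-function, from the theory of loop groups. Lowering the highest points of a path is the familiar method of peak reduction. The proofs below do not presuppose any of this.

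\section{Preliminaries}
In Sections 2--4 the letter $A$ stands for a principal ideal domain with field of fractions $F\neq A$. We put
\[R=A[t,t\inv],\qquad R_F=F[t,t\inv],\qquad M=R^2,\qquad V=R_F^2.\]
Elements of $V$ are columns, and $\det(x,y)\in R_F$ is the determinant of the matrix with columns $x,y$.

\subsection{Elementary subgroups}
For a commutative ring $B$ the group $\E_2(B)$ is generated by the upper and lower unitriangular matrices $x_{12}(b)$ and $x_{21}(b)$, $b\in B$. The group $\GE_2(B)$ is generated by $\E_2(B)$ and the invertible diagonal matrices. For $u\in B^\times$ put $w(u)=x_{12}(u)x_{21}(-u\inv)x_{12}(u)$. Then
\begin{equation}\label{eq:w} w(u)w(-1)=\mathrm{diag}(u,u\inv),\qquad w(u)^2=-1.\end{equation}
Diagonal matrices normalize $\E_2(B)$, so $\SL_2(B)=\E_2(B)$ if and only if $\GL_2(B)=\GE_2(B)$.

\begin{lemma}\label{lem:loc}
If $\GL_2(R)=\GE_2(R)$, then $\GL_2(A'[t,t\inv])=\GE_2(A'[t,t\inv])$ for every ring $A'$ between $A$ and $F$.
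\end{lemma}
\begin{proof}
The ring $A'$ is a localization of $A$. After multiplication by a unit of $A'$, a given $g\in\GL_2(A'[t,t\inv])$ has entries in $R$ and determinant $at^j$ with $a\in A\cap A'^\times$. If $a\in A^\times$ we are done. Otherwise let $p$ be a prime factor of $a$. Modulo $p$ the matrix $g$ is singular over the Euclidean ring $(A/p)[t,t\inv]$. Hence the first column of $ge$ is divisible by $p$ for some $e\in \E_2(R)$. Divide this column by $p\in A'^\times$ and use induction on the number of prime factors of $a$.
\end{proof}

The next result is needed only for Theorem~\ref{thm:nf}. It is due to L.~Vaserstein~\cite{Va72}, with a correction to the proof by B.~Liehl~\cite{Li81}.
\begin{externaltheorem}[Vaserstein--Liehl]\label{thm:VL}
Let $B$ be the ring of $S$-integers of a number field, where the finite set $S$ contains at least one finite place. Let $J$ be a nonzero ideal of $B$. Then $x_{12}(J)$ and $x_{21}(B)$ generate the group of all $(g_{ik})\in\SL_2(B)$ with $g_{11}-1,\ g_{22}-1,\ g_{12}\in J$.
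\end{externaltheorem}

\subsection{Indices and denominators}
We write the group of nonzero fractional ideals of $A$ multiplicatively, with unit element $1=A$, and put $|a|=aA$ for $a\in F^\times$. For an $A$-module $P$ of finite length, $|P|$ is the product of the annihilators of its composition factors. We put $[P:P']=|P/P'|$ whenever $P/P'$ has finite length.

An {\it admissible order} is a total order on the group of fractional ideals which is compatible with multiplication and well-orders the integral ideals. In such an order every proper integral ideal is $>1$, since otherwise its powers would decrease forever. For $A=\ZZ$ we identify fractional ideals with positive rational numbers and use their usual order. Then $|a|$ is the absolute value and $[P:P']$ is the ordinary index.

For a nonzero element $x$ of $V$ or of $R_F$ and a prime $p$ of $A$, let $-d_p(x)$ be the least $p$-adic valuation of a coefficient of $x$. Put $\den(x)=\prod_p|p|^{d_p(x)}$. By Gauss's lemma
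\begin{equation}\label{eq:gauss} d_p(fx)=d_p(f)+d_p(x)\qquad\text{for nonzero } f\in R_F,\ x\in V.\end{equation}
Also $d_p(x+y)\leq\max(d_p(x),d_p(y))$, with equality if $d_p(x)\neq d_p(y)$.

\subsection{Pairs of lattices}\label{sec:lattices}
A {\it lattice} in a two-dimensional $F$-space $W$ is a finitely generated $A$-submodule $\Lambda$ which spans $W$. A nonzero vector $x$ is {\it primitive} in $\Lambda$ if $\Lambda\cap Fx=Ax$. The vertices of the {\it Farey graph} of $\Lambda$ are the lines of $W$. Two lines are adjacent if they are spanned by the two vectors of a basis of $\Lambda$. Our first condition on $A$ is the following.
\begin{enumerate}
\item[(E)] One has $\GL_2(A)=\GE_2(A)$, and every element of $A$ is a sum of units.
\end{enumerate}

\begin{lemma}\label{lem:farey}
Assume {\rm(E)}. The Farey graph stays connected after deleting any set of pairwise non-adjacent vertices.
\end{lemma}
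\begin{proof}
The whole graph is connected because $\GL_2(A)=\GE_2(A)$. Suppose that a path passes through a deleted vertex $Fz$. Its two neighbours on the path can be written as $Fx$ and $F(x+az)$, where $(x,z)$ is a basis of $\Lambda$ and $a\in A$. Choose $0=a_0,a_1,\ldots,a_r=a$ with all $a_{i+1}-a_i\in A^\times$. The lines $F(x+a_iz)$ form a path. They are adjacent to $Fz$, so none of them is deleted.
\end{proof}

Let $\langle-,-\rangle$ be a nonzero alternating form on $W$. A lattice $\Lambda$ is {\it unimodular} if $\langle\Lambda,\Lambda\rangle=A$. Given unimodular lattices $\Lambda_+,\Lambda_-$ and a line $\ell$, we denote by $\ell_\pm$ a generator of $\ell\cap\Lambda_\pm$. The line is {\it balanced} if $A\ell_+=A\ell_-$. The {\it descent graph} of $(\Lambda_+,\Lambda_-)$ has the lines of $W$ as vertices, and has an edge between distinct lines $\ell,\ell'$ whenever $|\langle\ell_+,\ell'_-\rangle|<1$. Our second condition concerns $A$ together with an admissible order.
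\begin{enumerate}
\item[(C)] For any two distinct unimodular lattices, all unbalanced lines lie in one connected component of the descent graph.
\end{enumerate}

\section{Heights of planes and cusps}
This section introduces the triple $(\Lambda_+,\Lambda_-,h)$ and computes how it changes under a move of degree one. Conditions (E) and (C) play no role here.

\subsection{The triple attached to a plane}
A {\it frame} is a basis of the $R_F$-module $V$, and a {\it plane} is the $F$-span of a frame. Let $W$ be a plane. There are an integer $j$, the {\it degree} of $W$, and a nonzero alternating form $\langle-,-\rangle\colon W\times W\to F$ such that $\det(x,y)=\langle x,y\rangle t^j$ for $x,y\in W$. We have $V=\bigoplus_{i\in\ZZ}t^iW$. Let $\pi\colon V\to W$ be the projection to the summand with $i=0$, and put
\[V_\pm=\bigoplus_{i\geq0}t^{\pm i}W,\qquad M_\pm=M\cap V_\pm,\qquad \Lambda_\pm=\pi(M_\pm),\qquad H=M\cap W.\]
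Clearly $H\subseteq\Lambda_+\cap\Lambda_-$. The corresponding objects for a plane $W'$ carry a prime.

\begin{df}
The {\it height} of $W$ is $h(W)=[M:M_++t\inv M_-]=[M:tM_++M_-]$.
\end{df}
The two quotients are isomorphic via multiplication by $t$. They are torsion because $V=V_+\oplus t\inv V_-$. They are finitely generated because, for the standard basis $e_1,e_2$ of $M$, the vector $t^ie_k$ lies in $M_+$ for $i\gg0$ and in $t\inv M_-$ for $i\ll0$. So the height is well defined.

These constructions are equivariant under $\GL_2(R)$, and in particular under multiplication by $t$. The substitution $t\mapsto t\inv$ preserves $M$ and heights and exchanges the signs $+$ and $-$. The words ``by symmetry'' will refer to this substitution.

\begin{lemma}\label{lem:lattices}
The modules $\Lambda_\pm$ are unimodular lattices in $W$. The following are equivalent: $h(W)=1$; $H=\Lambda_+$; $H=\Lambda_-$; $W$ is spanned by an $R$-basis of $M$.
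\end{lemma}
\begin{proof}
The module $\Lambda_+$ spans $W$ because $H$ does. It lies in $\pi(M)$, which is generated by the finitely many nonzero vectors $\pi(t^ie_k)$. So it is a lattice.

Choose $m_1,m_2\in M_+$ lifting a basis of $\Lambda_+$. An element of $t^iM_+$ can be moved into $t^{i+1}M_+$ by subtracting an $A$-linear combination of $t^im_1$ and $t^im_2$. Iterating, we express $e_1$ and $e_2$ as $A((t))$-linear combinations of $m_1,m_2$. Hence $\det(m_1,m_2)$ is a unit of $A((t))$, and its lowest coefficient $\langle\pi m_1,\pi m_2\rangle$ is a unit of $A$. Thus $\Lambda_+$ is unimodular.

If $h(W)=1$, then $M=tM_++M_-$. Hence $M_+=tM_++H$ and $\Lambda_+=H$. If $\Lambda_+=H$, then an $A$-basis of $H$ has determinant in $R^\times$, so it is a basis of $M$. If $W$ is spanned by a basis of $M$, then plainly $h(W)=1$. The statements about $\Lambda_-$ follow by symmetry.
\end{proof}

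\begin{lemma}\label{lem:move}
Let $(x,y)$ be a basis of a plane $W$, with $x$ primitive in $\Lambda_+$ and $y$ primitive in $\Lambda_-$. Put $W'=Fx+Fty$. Then
\begin{equation}\label{eq:move} h(W')=|\langle x,y\rangle|\cdot h(W).\end{equation}
If $\langle x,y\rangle\in A^\times$, then $ty$ is primitive in $\Lambda'_+$ and $x$ is primitive in $\Lambda'_-$.
\end{lemma}
\begin{proof}
We have
\begin{equation}\label{eq:Vprime} V'_+=Fx\oplus tV_+,\qquad t\inv V'_-=Fy\oplus t\inv V_-.\end{equation}
Put $P=M_++t\inv M_-$ and $P'=M'_++t\inv M'_-$. By~\eqref{eq:Vprime} both $P$ and $P'$ meet $\Ker\pi$ exactly in $tM_++t\inv M_-$, while $\pi(P)=\Lambda_+$ and $\pi(P')=Ax+Ay$. Since $\Lambda_+$ is unimodular,
\[\frac{h(W')}{h(W)}=\frac{[\pi(M):Ax+Ay]}{[\pi(M):\Lambda_+]}=|\langle x,y\rangle|.\]

The elements of $M'_+$ whose image under $\pi'$ lies in $Fty$ form the module $M\cap(Fty+tV'_+)=tM_+$. If $m\in M_+$ and $\pi(m)=\alpha x+\beta y$, then $\pi'(tm)=\beta ty$. Suppose that $\langle x,y\rangle\in A^\times$. As $\langle x,\Lambda_+\rangle=A$, the coefficient $\beta$ runs exactly through $A$. So $ty$ is primitive in $\Lambda'_+$. By symmetry $t\inv x$ is primitive in the lattice $t\inv\Lambda'_-$ of the plane $Fy+Ft\inv x=t\inv W'$.
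\end{proof}

\begin{rem}
If $x$ and $y$ have coordinates $(1,m)$ and $(-a,1)$ in a basis of $\Lambda_+$, the factor in~\eqref{eq:move} is $|1+am|$. This is the counterpart of the rule from~\cite[\S~5.4]{LS20} quoted in the introduction.
\end{rem}

\subsection{Cusps}
A {\it cusp} is a direct summand $L$ of rank one of the $R_F$-module $V$. Choose a generator $v$ of $L$ with $\den(v)=1$. Then $L\cap M=Rv$ by~\eqref{eq:gauss}. The entries of $v$ generate the ideal $I=\det(v,M)$ of $R$. This ideal contains a nonzero element of $A$ and is not contained in $pR$ for any prime $p$ of $A$. Hence $R/I$ has finite length over $A$. We call $h(L)=[R:I]$ the {\it height} of $L$.

A cusp $L$ and a plane $W$ are {\it incident} if $L\cap W\neq0$. The map $\ell\mapsto R_F\ell$ is a bijection from the lines of $W$ to the cusps incident to $W$.

\begin{lemma}\label{lem:cusp}
To every plane $W$ and line $\ell\subset W$ one can attach integral ideals $z_\pm=z_\pm(W,\ell)$, invariant under $\GL_2(R)$ and exchanged by the symmetry, with the following properties.
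\begin{enumerate}[label=\normalfont(\arabic*)]
\item $h(W)=h(R_F\ell)\cdot z_+\cdot z_-$.
\item The ideal $\den(\ell_\pm)$ is integral and divides $z_\pm$. One has $z_\pm=1$ if and only if $\ell_\pm\in M$.
\item In the situation of Lemma~\ref{lem:move} one has $z_+(W',Fx)=z_+(W,Fx)/\den(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $v$ generate $H\cap\ell$, so that $\den(v)=1$. Put $L=R_F\ell$ and $I=\det(v,M)$. Let $j$ be the degree of $W$ and put $I_\pm=t^{-j}\det(v,M_\pm)$. Then $I_+$ is an ideal of $A[t]$ and $I_-$ is an ideal of $A[t\inv]$. The surjection $t^{-j}\det(v,-)\colon M\to I$ has kernel $Rv\subseteq tM_++M_-$. Therefore $h(W)=[I:tI_+\oplus I_-]$, and
\begin{equation}\label{eq:index} h(W)\cdot h(L)=[A[t]:I_+]\cdot[A[t\inv]:I_-].\end{equation}
In particular the ring $B=A[t]/I_+$ is Artinian. Since $M=\bigcup_it^{-i}M_+$, we have $B[t\inv]=R/I$. Thus $B\cong R/I\times B_0$, where $t$ is nilpotent in $B_0$. Put $z_+=|B_0|$ and define $z_-$ by symmetry. Now (1) follows from~\eqref{eq:index}.

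Write $v=c\,\ell_+$ with $c\in A$, so that $\den(\ell_+)=|c|$. The constant terms of the elements of $I_+$ form the ideal $\langle v,\Lambda_+\rangle=cA$. Hence $B_0/tB_0=B/tB=A/cA$. As $t$ is nilpotent in $B_0$, this proves (2).

For (3) take $\ell=Fx$. By~\eqref{eq:Vprime}, $M'_+$ consists of those $m\in M_+$ for which $t^{-j}\det(v,m)$ has zero constant term. The degree of $W'$ is $j+1$, so $I'_+=\{f\in A[t]\mid tf\in I_+\}$. Thus $A[t]/I'_+\cong tB$, and $|tB|=|B|/|c|$.
\end{proof}

\section{Calculations at a fixed height}\label{sec:fixed}
In this section we fix an admissible order and assume (E) and (C). Let $\YY$ be the bipartite graph whose vertices are the planes and the cusps, with edges given by incidence. By Lemma~\ref{lem:cusp} the height of a cusp is at most the height of any plane incident to it.

Fix an integral ideal $n>1$. For cusps $L,L'$ we write $L\sim L'$ if they are joined by a path in $\YY$ all of whose vertices have height $<n$. We use the same sign for lines or vectors spanning these cusps. Our aim is to show that a path never needs to pass through vertices of height $n$.

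Let $W$ be a plane of height $n$. A line $\ell\subset W$ is {\it low} if $h(R_F\ell)<n$. By Lemma~\ref{lem:cusp} this holds if and only if $\ell_+\notin M$ or $\ell_-\notin M$. If both vectors lie in $M$, then both generate $H\cap\ell$; so unbalanced lines are low. Low lines exist, since $H\neq\Lambda_+$ by Lemma~\ref{lem:lattices}.

\begin{lemma}\label{lem:unbalanced}
If $\ell,\ell'$ are unbalanced lines of a plane of height $n$, then $\ell\sim\ell'$.
\end{lemma}
\begin{proof}
By (C) it suffices to treat two distinct lines with $|\langle\ell_+,\ell'_-\rangle|<1$. Their cusps are both incident to the plane $\ell+t\ell'$, which has height $<n$ by~\eqref{eq:move}.
\end{proof}

\subsection{Flat frames}
No edge of the descent graph ends at a balanced line. To reach such lines we need moves that keep the height constant.
\begin{df}
A frame $(x,y)$ is {\it flat} if it spans a plane of height $n$, the vector $x$ is primitive in $\Lambda_+$, the vector $y$ is primitive in $\Lambda_-$, $\langle x,y\rangle\in A^\times$, and neither $x$ nor $y$ lies in $M$.
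\end{df}
By Lemma~\ref{lem:cusp}, for a flat frame both $\den(x)$ and $\den(y)$ are proper integral ideals dividing $n$.

\begin{lemma}\label{lem:step}
Let $(x,y)$ be a flat frame with $x\not\sim y$. Then the plane $W'=Fx+Fty$ is spanned by a flat frame $(x',y')$ with $x'\sim x$ and $y'\sim y$, of one of the following types:
\begin{enumerate}
\item[\rm(0)] $x'=x$ and $y'=ty$;
\item[\rm(I)] $x'=x$ and $y'=ty+cx$, where $c\in F\setminus A$ and $\den(x')$ divides $\den(y')$;
\item[\rm(II)] $x'=x+cty$ and $y'=ty$, where $c\in F\setminus A$ and $\den(y')$ divides $\den(x')$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:move} the plane $W'$ has height $n$, the vector $ty$ is primitive in $\Lambda'_+$, and $x$ is primitive in $\Lambda'_-$. Since $x\not\sim y$, Lemma~\ref{lem:unbalanced} shows that at least one of the lines $Fx$, $Fty$ is balanced in $W'$. If both are, then $(x,ty)$ is flat, and we are in case (0).

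Suppose that only $Fx$ is balanced. Then $x$ is primitive in both unimodular lattices, so
\[\Lambda'_+=Ax+Aty,\qquad \Lambda'_-=Ax+A(ty+cx)\]
for some $c\in F$, which we may vary in its coset modulo $A$. As $Fty$ is unbalanced, $c\notin A$. Hence $y'=ty+cx$ does not lie in $\Lambda'_+$, so $Fy'$ is unbalanced too. Lemma~\ref{lem:unbalanced} gives $y'\sim y$.

Let $p$ be a prime dividing $\den(x)$. If two elements $c_1\neq c_2$ of the coset both satisfy $d_p(ty+c_ix)<d_p(x)$, then $d_p((c_1-c_2)x)<d_p(x)$, that is, $p$ divides $c_1-c_2$. By the Chinese remainder theorem we can therefore choose $c$ with $d_p(y')\geq d_p(x)$ for all such $p$. The ideal $\den(y')$ is integral by Lemma~\ref{lem:cusp}(2), so $\den(x)$ divides it. In particular $y'\notin M$, and $(x,y')$ is a flat frame of type (I).

If only $Fty$ is balanced, then $\Lambda'_-=Ax+Aty$ and $\Lambda'_+=A(x+cty)+Aty$ with $c\notin A$. The same argument gives a frame of type (II).
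\end{proof}

\begin{prop}\label{prop:flat}
For every flat frame $(x,y)$ one has $x\sim y$.
\end{prop}
\begin{proof}
Suppose not. Applying Lemma~\ref{lem:step} repeatedly, we obtain an infinite sequence of flat frames $(x_i,y_i)$, $i\geq0$, spanning planes $W_i$. Write $y_i=t^iu_i$. A step of type (0) changes neither $x_i$ nor $u_i$. The other steps change one of them:
\begin{equation}\label{eq:steps}
\text{(I)}\quad u_{i+1}=u_i+c_it^{-i-1}x_i,\qquad\qquad \text{(II)}\quad x_{i+1}=x_i+c_it^{i+1}u_i,
\end{equation}
where $c_i\notin A$.

Suppose that there are only finitely many steps of type (II). Then $x_i$ is eventually constant. By Lemma~\ref{lem:cusp}(3), each later step divides the integral ideal $z_+(W_i,Fx_i)$ by the proper ideal $\den(x_i)$. This is impossible. Likewise, if there are only finitely many steps of type (I), then $u_i$ is eventually constant, and the symmetric argument applies to $z_-(t^{-i}W_i,Fu_i)$. So both types occur infinitely often.

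Cut the sequence of steps into consecutive finite blocks, numbered by $k\geq1$, so that each block contains steps of exactly one of the types (I), (II), and the types alternate. During the $k$-th block one of the two vectors $x_i,u_i$ keeps a constant value $a_k$. The other changes from $a_{k-1}$ to
\[a_{k+1}=a_{k-1}+f_ka_k,\qquad f_k\in R_F.\]
By~\eqref{eq:steps}, different steps of a block contribute different powers of $t$ to $f_k$. Hence $f_k\notin R$. The divisibility in Lemma~\ref{lem:step}, applied to the last step of type (I) or (II) in the block, shows that $\den(a_k)$ divides $\den(a_{k+1})$ for all $k\geq1$.

Now let $k\geq2$ and choose a prime $p$ with $d_p(f_k)>0$. By~\eqref{eq:gauss}
\[d_p(a_{k-1})\leq d_p(a_k)<d_p(f_ka_k),\]
and therefore $d_p(a_{k+1})>d_p(a_k)$. Thus $\den(a_k)$ is a proper divisor of $\den(a_{k+1})$ for every $k\geq2$. But all these ideals divide $n$, a contradiction.
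\end{proof}

\begin{corollary}\label{cor:plane}
If $\ell,\ell'$ are low lines of a plane $W$ of height $n$, then $\ell\sim\ell'$.
\end{corollary}
\begin{proof}
First let $\Lambda_+\neq\Lambda_-$. By Lemma~\ref{lem:unbalanced} it suffices to connect each balanced low line $\ell$ to an unbalanced line. Put $x=\ell_+$, so that $x\notin M$, and complete $x$ to a basis $(x,y)$ of $\Lambda_-$. Replacing $y$ by $x+y$ if necessary, we may assume $y\notin M$. Then $(x,y)$ is flat, so $x\sim y$. The line $Fy$ is unbalanced, since otherwise $(x,y)$ would also be a basis of $\Lambda_+$.

Now let $\Lambda_+=\Lambda_-=\Lambda$. The lines that are not low are those whose primitive vectors lie in $H$. Since $H\neq\Lambda$, no two of them are adjacent in the Farey graph of $\Lambda$. By Lemma~\ref{lem:farey} we may assume that $\ell$ and $\ell'$ are adjacent. Their primitive vectors then form a flat frame, and Proposition~\ref{prop:flat} applies.
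\end{proof}
For a plane $W$ of height $n$ we denote by $\kappa(W)$ the common $\sim$-class of its low lines.

\subsection{Planes through a cusp of the same height}
\begin{prop}\label{prop:cusp}
Let $L$ be a cusp of height $n$. Then $\kappa$ takes the same value on all planes of height $n$ incident to $L$.
\end{prop}
\begin{proof}
Write $L\cap M=Rv$, and let $\mathcal P$ be the set of planes of height $n$ containing $v$. Every plane incident to $L$ contains $t^iv$ for some $i$, and $\kappa(tW)=\kappa(W)$. So it suffices to show that $\kappa$ is constant on $\mathcal P$. By a {\it class} we mean a nonempty fibre of $\kappa$ on $\mathcal P$. By Lemma~\ref{lem:cusp}, for every $W\in\mathcal P$ the vector $v$ is primitive in both $\Lambda_+$ and $\Lambda_-$.

We first check that every class contains planes of all degrees. Let $W\in\mathcal P$ have degree $j$, and complete $v$ to a basis $(v,y)$ of $\Lambda_-$. Since $H\neq\Lambda_-$, we have $y\notin M$, so the cusp $R_Fy$ has height $<n$. By~\eqref{eq:move} the plane $Fv+Fty$, of degree $j+1$, belongs to $\mathcal P$. It is incident to $R_Fy$, so it lies in the class of $W$. By symmetry this class also contains a plane of degree $j-1$.

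For $r\in R$ define $T_r\in\SL_2(R)$ by $T_r(x)=x+r\det(v,x)v$. Then $T_{r+s}=T_rT_s$. These maps fix $v$ and act on $\YY$ preserving heights, so they permute the classes. For $a\in A$ the map $T_{at^{-j}}$ stabilizes each plane of degree $j$ in $\mathcal P$, and hence each class. Consequently every $T_r$ stabilizes every class.

It remains to show that the maps $T_r$ act transitively on the planes of degree $0$ in $\mathcal P$. Write two such planes as $W=Fv+Fu$ and $W'=Fv+Fu'$ with $\det(v,u)=\det(v,u')=1$. Then $u'=u+fv$ for some $f\in R_F$. Since $\langle v,\Lambda_+\rangle=A$, there is an element $m=au+bv$ of $M$ with $a,b\in F[t]$ and $a(0)=1$. Moreover $a=\det(v,m)\in A[t]$. Choose $m'=a'u'+b'v$ in the same way for $W'$. Then
\[am'-a'm=(aa'f+ab'-a'b)\,v\in L\cap M=Rv.\]
As $aa'$ is a unit of $A[[t]]$, we get $f\in A((t))+F[[t]]$. So the coefficients of $f$ in negative degrees lie in $A$. By symmetry so do those in positive degrees. Thus $f\in r+F$ for some $r\in R$, and $W'=T_r(W)$.
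\end{proof}

\section{Proof of the main results}
We first combine the results of Section~\ref{sec:fixed} into a criterion for elementary generation. We then verify it for $\ZZ$ and for rings of $S$-integers.

\subsection{A criterion for elementary generation}
\begin{theorem}\label{thm:criterion}
Let $A$ be a principal ideal domain which satisfies {\rm(E)}, and satisfies {\rm(C)} for some admissible order. Then $\SL_2(A[t,t\inv])=\E_2(A[t,t\inv])$.
\end{theorem}
\begin{proof}
The ring $R_F$ is Euclidean, so any two frames differ by right multiplication by a product of elementary and diagonal matrices over $R_F$. Each factor preserves the cusp of at least one vector of the frame. Hence $\YY$ is connected.

Let $g\in\GL_2(R)$. The planes spanned by the columns of $1$ and of $g$ have height $1$. Among the paths joining them choose one whose largest height $n$ is as small as possible. Suppose that $n>1$, and consider a maximal segment of the path consisting of vertices of height $n$. A cusp is never higher than an incident plane. So the segment begins and ends with planes, and the two vertices next to it are cusps $L,L'$ of height $<n$. By Proposition~\ref{prop:cusp}, $\kappa$ is constant on the planes of the segment, whence $L\sim L'$ by Corollary~\ref{cor:plane}. Thus all such segments can be bypassed through vertices of height $<n$. This contradicts the choice of the path, so $n=1$.

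If $W$ has height $1$, an $A$-basis of $H$ is the set of columns of a matrix $g_W\in\GL_2(R)$. By (E) the coset $g_W\GE_2(R)$ depends only on $W$. Suppose that two planes $W,W'$ of height $1$ are incident to the same cusp. We can choose the first columns of both $g_W$ and $g_{W'}$ in this cusp. Then $g_W\inv g_{W'}$ is triangular, and the two cosets agree. Following our path we obtain $g\in\GE_2(R)$.
\end{proof}

\subsection{The ring of rational integers}
\begin{prop}\label{prop:Z}
The ring $\ZZ$, with the usual order, satisfies {\rm(E)} and {\rm(C)}.
\end{prop}
\begin{proof}
Condition (E) is clear. Let $\Lambda_+\neq\Lambda_-$ be unimodular lattices. No two balanced lines are adjacent in the Farey graph of $\Lambda_+$, since otherwise the two lattices would have a common basis. By Lemma~\ref{lem:farey} it suffices to join $\QQ x$ and $\QQ x'$ in the descent graph when $(x,x')$ is a basis of $\Lambda_+$ and both lines are unbalanced.

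Use coordinates with respect to $(x,x')$, so that $\Lambda_-$ has covolume $1$. We claim that $\Lambda_-$ contains a nonzero vector $y=(\alpha,\beta)$ with $|\alpha|<1$ and $|\beta|<1$. By Minkowski's theorem on linear forms, $\Lambda_-$ contains a nonzero vector with $|\alpha|\leq1$, $|\beta|<1$, and a nonzero vector with $|\alpha|<1$, $|\beta|\leq1$. If the claim fails, these are, up to sign, $(1,\beta_1)$ and $(\alpha_2,1)$ with $|\beta_1|,|\alpha_2|<1$. Their determinant $1-\alpha_2\beta_1$ is an integer strictly between $0$ and $2$. So they form a basis of $\Lambda_-$, and $\alpha_2\beta_1=0$. Then $x$ or $x'$ is primitive in $\Lambda_-$, contrary to our assumption. This proves the claim.

We may take $y$ primitive in $\Lambda_-$. We have $|\langle x,y\rangle|=|\beta|<1$ and $|\langle x',y\rangle|=|\alpha|<1$. So each of the lines $\QQ x$, $\QQ x'$ either equals $\QQ y$ or is joined to it by an edge.
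\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first assertion follows from Theorem~\ref{thm:criterion} and Proposition~\ref{prop:Z}, and the last one then follows from Lemma~\ref{lem:loc}. By~\eqref{eq:w} the group generated by the four listed matrices contains $\mathrm{diag}(t,t\inv)$. Conjugating them by its powers yields $x_{12}(t^i)$ and $x_{21}(t^i)$ for all $i\in\ZZ$, and these generate $\E_2(\ZZ[t,t\inv])$.
\end{proof}

\begin{corollary}\label{cor:ab}
The abelianization of $\SL_2(\ZZ[t,t\inv])$ is isomorphic to $\ZZ/12\oplus\ZZ/6$.
\end{corollary}
\begin{proof}
Let $\varepsilon(r)$ be the class of $x_{12}(r)$. This matrix is conjugate to $x_{21}(-r)$ and to $x_{12}(t^2r)$. By Theorem~\ref{thm:main} the abelianization is therefore generated by $\varepsilon(1)$ and $\varepsilon(t)$, and $w(u)$ has class $3\varepsilon(u)$. From $w(1)^2=w(t)^2=-1$ we get $12\varepsilon(1)=0$ and $6(\varepsilon(1)-\varepsilon(t))=0$. So the abelianization is a quotient of $\ZZ/12\oplus\ZZ/6$.

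The abelianization of $\SL_2(\ZZ)$ is $\ZZ/12$, generated by the class of $x_{12}(1)$. The two substitutions $t=\pm1$ send $\varepsilon(1)$ and $\varepsilon(t)$ to $(1,1)$ and $(1,-1)$ in $(\ZZ/12)^2$. These elements generate a subgroup of order $72$.
\end{proof}

\begin{rem}
Here is a small example. For $f=1+t$ consider the matrix of Cohn's type
\[\begin{pmatrix}1+3f&-f^2\\9&1-3f\end{pmatrix}\in\SL_2(\ZZ[t]),\]
with columns $c_1,c_2$. Since $t$ is a unit, we may replace $c_1$ by $-tc_1-3c_2$, which has entries $(3+2t,\,6)$. Elementary row operations turn this column successively into $(3+2t,\,-4t)$, $(2t-1,\,-4t)$, $(2t-1,\,-2)$ and $(-1,\,-2)$. An invertible $2\times2$ matrix with a unit entry lies in $\GE_2$, so our matrix is elementary over $\ZZ[t,t\inv]$.
\end{rem}

\subsection{Rings of \texorpdfstring{$S$}{S}-integers}
Let $K$ be a number field of degree $d$ with ring of integers $\OO$. For a maximal ideal $\pp$ of $\OO$, let $U_\pp\leq K^\times$ be the group of elements whose factorization involves only prime ideals of smaller norm than $\pp$.

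\begin{lemma}\label{lem:dense}For all but finitely many $\pp$, the map $U_\pp\to(\OO/\pp^k)^\times$ is surjective for every $k\geq1$.
\end{lemma}
\begin{proof}
Let $q$ be the norm of $\pp$ and $p$ its residue characteristic. We may assume that $p$ is large, odd and unramified in $K$.

Fix a $\ZZ$-basis of $\OO$, and let $X$ be the set of elements of $\OO$ with all coordinates in $[0,q^{1/(2d)}]$. It has more than $\sqrt q$ elements. Nonzero differences of elements of $X$ have norm $O(\sqrt q)$, so for large $q$ they lie in $U_\pp$. For $\theta\in(\OO/\pp)^\times$ the map $X\times X\to\OO/\pp$, $(a,b)\mapsto a-\theta b$, is not injective. Hence $\theta$ is the class of a quotient of two nonzero differences. This settles the case $k=1$.

Let $\Ht$ be the multiplicative Weil height relative to $K$. The numerator and denominator ideals of $\alpha\in K^\times$ have norm at most $\Ht(\alpha)$, and $\Ht(\alpha-\beta)\leq2^d\Ht(\alpha)\Ht(\beta)$. So the elements $\alpha\in K^\times$ with $\Ht(\alpha)\leq2^{-d}q$ lie in $U_\pp$ and are pairwise incongruent modulo $\pp^2$. By Schanuel's theorem~\cite{Sc79}, the number of elements of $K$ of height at most $T$ is asymptotic to a positive constant times $T^2$. Thus the index of the image of $U_\pp$ in $(\OO/\pp^2)^\times$ is bounded independently of $\pp$. For large $p$ this index is prime to $p$, so the image contains the $p$-group $(1+\pp)/(1+\pp^2)$. This settles the case $k=2$.

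Since $p$ is odd and unramified, the $p$-th power map sends $(1+\pp^i)/(1+\pp^{i+1})$ onto $(1+\pp^{i+1})/(1+\pp^{i+2})$ for all $i\geq1$. The general case follows by induction on $k$.
\end{proof}

Choose $N>1$ so that the ring $A=\OO[1/N]$ is a principal ideal domain, the elements of some $\ZZ$-basis of $\OO$ are units of $A$, and all the exceptional primes of Lemma~\ref{lem:dense} divide $N$. List the primes $p_1,p_2,\ldots$ of $A$, up to units, in order of non-decreasing norm. Declare a fractional ideal $\prod_i|p_i|^{k_i}\neq1$ to be $<1$ if its last nonzero exponent $k_i$ is negative. This defines an admissible order, under which the integral ideals have order type $\omega^\omega$.

\begin{prop}\label{prop:OS}
The ring $A=\OO[1/N]$, with this order, satisfies {\rm(E)} and {\rm(C)}.
\end{prop}
\begin{proof}
Condition (E) follows from the choice of $N$ and from Theorem~\ref{thm:VL} with $J=B=A$.

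Let $\Lambda_+\neq\Lambda_-$ be unimodular lattices. By the elementary divisor theorem we can choose coordinates in which $\Lambda_+=A\oplus A$ and $\Lambda_-=mA\oplus m\inv A$ for a non-unit $m\in A$. Let $p=p_i$ be the last prime dividing $m$, and put $B=A[(p_1\cdots p_{i-1})\inv]$. Then $mB$ is a positive power of $pB$. Consider the group
\[\Gamma=\left\{\begin{pmatrix}a&m^2b\\c&e\end{pmatrix}\in\GL_2(B)\ \middle|\ a,b,c,e\in B\right\}.\]
By Lemma~\ref{lem:dense} the map $B^\times\to(B/m^2B)^\times$ is surjective. So multiplication by a diagonal matrix turns any element of $\Gamma$ into one of determinant $1$ with $a\equiv e\equiv1\pmod{m^2}$. By Theorem~\ref{thm:VL}, $\Gamma$ is therefore generated by its triangular elements.

Let $\ell,\ell'$ be the lines spanned by the first and second columns of $\gamma\in\Gamma$. The first column is primitive in $B\Lambda_+$, and the second column divided by $m$ is primitive in $B\Lambda_-$. Hence $\langle\ell_+,\ell'_-\rangle\in m\inv B^\times$. By the definition of our order, $\ell$ and $\ell'$ are joined in the descent graph. Right multiplication by a triangular matrix preserves one of these two lines. So all lines spanned by columns of elements of $\Gamma$ lie in one component $\mathcal C$.

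Since $B$ is a principal ideal domain, $\mathcal C$ contains the line of every primitive vector $(a,c)$ of $\Lambda_+$ with $p\nmid a$, and the line of every primitive vector $(mb,m\inv e)$ of $\Lambda_-$ with $p\nmid e$. In particular, if $(x,y)$ is a basis of either lattice, then $\mathcal C$ contains at least one of the lines $Ky$ and $K(x+y)$.

Now let $\ell$ be unbalanced, so that $\ell_+=r\ell_-$ with $|r|\neq1$. If $|r|<1$, complete $\ell_-$ to a basis $(\ell_-,y)$ of $\Lambda_-$ with $Ky\in\mathcal C$. Then $|\langle\ell_+,y\rangle|=|r|<1$. If $|r|>1$, complete $\ell_+$ to a basis $(\ell_+,y)$ of $\Lambda_+$ with $Ky\in\mathcal C$. Then $|\langle y,\ell_-\rangle|=|r|\inv<1$. In both cases $\ell\in\mathcal C$, which proves (C).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nf}]
The first assertion follows from Proposition~\ref{prop:OS}, Theorem~\ref{thm:criterion} and Lemma~\ref{lem:loc}.

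A finitely generated ring $A$ between $\OO[1/N]$ and $K$ is a ring of $S$-integers with $S$ finite. Hence the unit group of $R=A[t,t\inv]$ is finitely generated, and by the choice of $N$ it generates $R$ additively. So $\E_2(R)$ is generated by the matrices $\mathrm{diag}(u,u\inv)$, with $u$ in a finite generating set of $R^\times$, together with $x_{12}(u)$ and $x_{21}(u)$, with $u$ in a set of representatives of the finite group $R^\times/R^{\times2}$.
\end{proof}

\end{document}
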